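\documentclass[11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Weyl-type bounds with the Weyl constant]{Weyl-type bounds with the Weyl constant for Neumann, Robin and Steklov eigenvalues}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Kr\"oger's sharp lower bound for the Riesz means of Neumann eigenvalues, known since 1992 for exponents $\gamma\geq1$, holds for all $\gamma\geq\frac12$ on every bounded open subset of $\R^n$. We also prove the corresponding bound for the Robin problem. It follows that P\'olya's conjecture for Neumann eigenvalues is true, in every dimension, for cylinders and for sectors of solids of revolution with an arbitrary cross-section. Finally, we show that the Steklov eigenvalues of a right cylinder with Lipschitz base satisfy
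$\sigma_k(\Omega)|\partial\Omega|\leq4\pi^2\omega_n^{-2/n}|\Omega|^{(n-2)/n}(k-1)^{2/n}$.
For $n\geq3$ this gives the best constant, among cylinders, in the isoperimetric bound of Colbois, El Soufi and Girouard.
\end{abstract}

\maketitle

\section{Introduction and description of the results}

This note concerns upper bounds for eigenvalues which hold for every index and carry exactly the constant of Weyl's law. Let $\Omega$ be a bounded Lipschitz domain in $\R^n$ with outer unit normal $N$, let $\Delta=-\sum_i\partial^2_{ii}$, and let $\alpha\in\R$. We consider the Steklov and the Robin problems
$$
\begin{cases}
\Delta u=0\,,&{\rm in\ }\Omega\,,\\
\partial_Nu=\sigma u\,,&{\rm on\ }\partial\Omega\,,
\end{cases}
\qquad\qquad
\begin{cases}
\Delta u=\lambda u\,,&{\rm in\ }\Omega\,,\\
\partial_Nu=\alpha u\,,&{\rm on\ }\partial\Omega\,.
\end{cases}
$$
Their eigenvalues, repeated according to multiplicity, are denoted by
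$$
0=\sigma_1(\Omega)<\sigma_2(\Omega)\leq\cdots,\qquad\qquad
\lambda_{1,\alpha}(\Omega)<\lambda_{2,\alpha}(\Omega)\leq\cdots.
$$
The Neumann eigenvalues are $\mu_k(\Omega):=\lambda_{k,0}(\Omega)$. They make sense for any bounded open set, as min-max values in $H^1(\Omega)$. We write $\omega_n$ for the volume of the unit ball, and we set
$$
\cN_\alpha(\Omega;E):=\#\{k:\lambda_{k,\alpha}(\Omega)<E\},\qquad
L_{\gamma,n}:=\frac1{(2\pi)^n}\int_{|\xi|<1}(1-|\xi|^2)^\gamma\,d\xi,
$$
and $W_n:=L_{0,n}^{-2/n}=4\pi^2\omega_n^{-2/n}$.

\smallskip

Girouard and Polterovich \cite[Open Problem 5]{GiPo} asked whether the Steklov Weyl law can be turned into a bound $|\partial\Omega|^{1/(n-1)}\sigma_k(\Omega)\leq C_nk^{1/(n-1)}$ valid for all $\Omega$ and $k$. Provenzano \cite{Pr} has recently shown that this is impossible for $n\geq3$, and has found the correct power of $k$. His examples are finely perforated balls. Up to a constant, they saturate the bound of Colbois, El Soufi and Girouard \cite{CEG}:
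\begin{equation}\label{CEG}
\sigma_k(\Omega)|\partial\Omega|\leq C_n|\Omega|^{\frac{n-2}n}k^{\frac2n}.
\end{equation}
The source of this behaviour is the homogenisation theorem of Girouard, Henrot and Lagac\'e \cite{GHL}. By perforating a smooth domain $\Omega$, one can bring the left-hand side of \eqref{CEG} as close as one wishes to $\mu_k(\Omega)|\Omega|$, at a negligible cost in volume. The Weyl law that governs \eqref{CEG} is therefore the Neumann one,
$$
\mu_k(\Omega)\sim W_n\left(k/|\Omega|\right)^{\frac2n},\qquad k\to\infty,
$$
and in particular $C_n\geq W_n$. For Neumann eigenvalues, the counterpart of the question in \cite{GiPo}, with the exact constant, is P\'olya's conjecture:
\begin{equation}\label{polya}
\mu_k(\Omega)\leq W_n\left(\frac{k-1}{|\Omega|}\right)^{\frac2n}\qquad\text{for all }k\geq1.
\end{equation}

Inequality \eqref{polya} holds for domains which tile the space \cite{Po,Ke}, and for a product when it holds for a factor of dimension at least two \cite{La}. It has been proved for disks and circular sectors \cite{FLPS}, thin products \cite{HW}, balls \cite{FLPS2,Li1}, annuli and spherical shells \cite{DS,Li2}, and very recently for simply connected planar Lipschitz domains \cite{SN} (the Dirichlet version is due to Tang and Wang \cite{TW}). See \cite{Fi,HJLW,Opt} for further estimates. In general it is open.

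On an arbitrary domain the Weyl constant is available after averaging. Kr\"oger's theorem \cite{Kr}, in the form given in \cite{La}, states that
\begin{equation}\label{kroger}
\sum_k\big(E-\mu_k(\Omega)\big)_+^\gamma\geq L_{\gamma,n}|\Omega|E^{\gamma+\frac n2},\qquad E\geq0,
\end{equation}
for $\gamma\geq1$. The inequality becomes stronger as $\gamma$ decreases, and for $\gamma=0$ it is \eqref{polya}. The known proofs use the convexity of $x\mapsto x_+^\gamma$, which is lost below $\gamma=1$. Frank and Larson \cite{FL} showed that \eqref{kroger} persists for some $\gamma<1$ if $\Omega$ is convex. As far as we know, the following question has remained open:

\smallskip
{\it does \eqref{kroger} hold on every domain for some exponent $\gamma<1$?}
\smallskip

Our first theorem covers half of the missing range. It also includes the Robin problem, which is the link between Steklov and Neumann eigenvalues used in \cite{Pr}.

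\begin{thm}\label{main}
Let $n\geq1$ and $\gamma\geq\frac12$. Then \eqref{kroger} holds for every bounded open set $\Omega\subset\R^n$. If $\Omega$ is a bounded Lipschitz domain, then for all $\alpha,E\in\R$
\begin{equation}\label{half}
\sum_k\big(E-\lambda_{k,\alpha}(\Omega)\big)_+^\gamma\geq L_{\gamma,n}|\Omega|\left(E+\alpha\frac{|\partial\Omega|}{|\Omega|}\right)_+^{\gamma+\frac n2}.
\end{equation}
\end{thm}

By Weyl's law, the constant $L_{\gamma,n}$ cannot be increased. Some restriction on $\gamma$ is needed in \eqref{half}, and $\frac12$ is the exact threshold when $n=1$; see Remark \ref{rem_sharp}. Taking $\gamma=\frac12$ and $E=\mu_k(\Omega)$ in \eqref{kroger}, we find $L_{1/2,n}|\Omega|\mu_k(\Omega)^{n/2}\leq k-1$. In the plane this reads $\mu_k(\Omega)|\Omega|\leq6\pi(k-1)$, where Kr\"oger's constant is $8\pi$.

\smallskip

The exponent $\frac12$ has a geometric meaning: Riesz means of this order count the eigenvalues of a domain with one more dimension. We obtain in this way P\'olya's conjecture for domains swept out by translating or rotating a completely arbitrary cross-section.

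\begin{thm}\label{main2}
Let $n\geq2$. P\'olya's inequality \eqref{polya} holds for the following sets.
\begin{enumerate}
\item[(i)] {\rm Cylinders:}
$$
\Omega=\{(x,s):x\in D,\ f(x)<s<f(x)+h\},
$$
where $D\subset\R^{n-1}$ is a bounded open set, $f:D\to\R$ is bounded and continuous, and $h>0$.
\item[(ii)] {\rm Sectors of solids of revolution:}
$$
\Omega=\{(r\cos\theta,r\sin\theta,y):(r,y)\in D,\ f(r,y)<\theta<f(r,y)+h\},
$$
where $D\subset(0,\infty)\times\R^{n-2}$ is a bounded open set, $f:D\to\R$ is continuous, and $0<h\leq2\pi$.
\end{enumerate}
\end{thm}

Nothing is assumed about the topology, the regularity or the spectrum of $D$, nor about the smallness of $h$. Thus P\'olya's hypothesis that $\Omega$ tiles the whole space can be replaced, in these cases, by tiling along a single direction.

\smallskip

We now return to the Steklov problem, and ask:

\smallskip
{\it does \eqref{CEG} hold with the Weyl constant $W_n$?}
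\smallskip

For general planar domains it does not, since the best constant is $8\pi=2W_2$ by a theorem of Girouard, Karpukhin and Lagac\'e \cite{GKL}. In dimension $n\geq7$, Vinokurov \cite{Vi} found the sharp bounds for the first two non-zero eigenvalues. For $n\geq3$, the best constant valid for all $k$ is unknown. We determine it for cylinders.

\begin{thm}\label{main3}
Let $n\geq2$ and $\Omega=D\times(0,h)$, where $D\subset\R^{n-1}$ is a bounded Lipschitz domain and $h>0$. Then, for all $\alpha\geq0$ and $E\in\R$,
\begin{equation}\label{count}
\cN_\alpha(\Omega;E)\geq L_{0,n}|\Omega|\left(E+\alpha\frac{|\partial\Omega|}{|\Omega|}\right)_+^{\frac n2}.
\end{equation}
In particular, for every $k\geq1$,
\begin{equation}\label{steklov}
\sigma_k(\Omega)|\partial\Omega|\leq W_n|\Omega|^{\frac{n-2}n}(k-1)^{\frac2n}.
\end{equation}
If $n\geq3$, no constant smaller than $W_n$ makes \eqref{steklov} true for all such $\Omega$ and all $k$.
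\end{thm}

The proof of Theorem \ref{main} treats one coordinate $t$ differently from the others. In the other $n-1$ coordinates we use functions of bounded frequency, as Kr\"oger does in all $n$. In the variable $t$ we make no such restriction. Instead, we bound the integral of $|\partial_tu|^2+\kappa^2|u|^2$ over $\Omega$ by the integral over the whole space. What remains is a Schr\"odinger operator on the line. Its potential is matrix-valued and changes sign, and the integral of its trace does not depend on the shape of $\Omega$. For such an operator, the sum of the square roots of the moduli of the negative eigenvalues is at least one quarter of that integral, and this is exactly the Weyl constant.

The one-dimensional inequality is not new. In the scalar case it is due to Glaser, Grosse and Martin \cite{GGM} and to Schmincke \cite{Sch}, and it follows from the first trace formula of Zakharov and Faddeev \cite{ZF}. For smooth matrix potentials it is contained in the trace formulas of Laptev and Weidl \cite{LW}. The idea of raising the dimension by means of matrix potentials also comes from \cite{LW}, where it produces upper bounds for Riesz means. Our contribution is the reduction of the Neumann and Robin problems to this inequality.

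We do not prove \eqref{polya} for general domains, nor for solids of revolution which have not been cut open. The method gives no information on Dirichlet eigenvalues.

\smallskip

Sections \ref{s2}, \ref{s3} and \ref{s4} contain the proofs of Theorems \ref{main}, \ref{main2} and \ref{main3}, respectively. They rely on Lemmas \ref{lem_line}, \ref{lem_interval} and \ref{lem_holes}, which are proved in Section \ref{s5}.

\section{Proof of Theorem \ref{main}}\label{s2}

The {\it index} $\ind q$ of a Hermitian form $q$ is the supremum of the dimensions of the subspaces on which $q$ is negative definite. By the min-max principle, $\cN_\alpha(\Omega;E)$ is the index of
\begin{equation}\label{form}
\int_\Omega|\nabla u|^2-\alpha\int_{\partial\Omega}|u|^2-E\int_\Omega|u|^2,\qquad u\in H^1(\Omega),
\end{equation}
where the boundary term is absent if $\alpha=0$. Moreover,
\begin{equation}\label{layer}
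\sum_k\big(E-\lambda_{k,\alpha}(\Omega)\big)_+^{\frac12}=\int_0^\infty\cN_\alpha(\Omega;E-\kappa^2)\,d\kappa.
\end{equation}
Both sides may be infinite when $\Omega$ is irregular. Integrating out one variable in the definition of $L_{\gamma,n}$, we get
\begin{equation}\label{constants}
L_{\frac12,n}=\tfrac14L_{1,n-1},\qquad L_{0,n}=\tfrac1\pi L_{\frac12,n-1},
\end{equation}
with the convention $L_{\gamma,0}=1$.

\subsection{An inequality on the line}
We need the inequality of \cite{GGM,Sch,LW} for potentials which are measures, and we include a proof in Section \ref{s5}.

\begin{lem}\label{lem_line}
Let $V$ be a finite Borel measure on $\R$ with values in the Hermitian $M\times M$ matrices, such that $\int|t|\,d|V|(t)<\infty$. For $\kappa>0$ and $c\in H^1(\R;\C^M)$ set
$$
q^V_\kappa(c):=\int_\R\big(|c'|^2+\kappa^2|c|^2\big)\,dt-\int_\R\langle dV(t)\,c(t),c(t)\rangle.
$$
Then
$$
\int_0^\infty\ind q^V_\kappa\,d\kappa\geq\frac14\tr V(\R).
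$$
\end{lem}

\subsection{From the line to $\R^n$}
We write the points of $\R^n$ as $(t,y)\in\R\times\R^{n-1}$. Let $\mathcal U$ be the linear span of the functions $c(t)\psi(y)$, where $c\in H^1(\R)$ and $\psi\in L^2(\R^{n-1})$ has a compactly supported Fourier transform. (If $n=1$, then $\mathcal U=H^1(\R)$.) Every $u\in\mathcal U$ belongs to $H^1(\R^n)$, and both $u$ and $\nabla_yu$ are bounded and continuous.

\begin{lem}\label{lem_lift}
Let $m\neq0$ be a finite positive Borel measure on $\R^n$ and let $\nu$ be a finite signed one. Assume that $|t|$ is integrable with respect to $m$ and $|\nu|$. For $\kappa>0$ and $u\in\mathcal U$ set
$$
\cQ_\kappa(u):=\int_{\R^n}\big(|\partial_tu|^2+\kappa^2|u|^2\big)\,dt\,dy+\int_{\R^n}|\nabla_yu|^2\,dm-\int_{\R^n}|u|^2\,d\nu.
$$
Then, with $b:=\nu(\R^n)/m(\R^n)$,
$$
\int_0^\infty\ind\cQ_\kappa\,d\kappa\geq L_{\frac12,n}\,m(\R^n)\,b_+^{\frac{n+1}2}.
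$$
\end{lem}

\begin{proof}
For $n=1$ this is Lemma \ref{lem_line} with $M=1$. Let $n\geq2$. We may assume that $b>0$. Take an orthonormal basis $\{\psi_i\}_{i\geq1}$ of the subspace of $L^2(\R^{n-1})$ formed by the functions whose Fourier transform is supported in $\{|\eta|^2\leq b\}$. By Parseval's identity, at every point $y$
\begin{equation}\label{parseval}
\sum_i|\psi_i(y)|^2=\int_{|\eta|^2<b}\frac{d\eta}{(2\pi)^{n-1}},\qquad
\sum_i|\nabla\psi_i(y)|^2=\int_{|\eta|^2<b}\frac{|\eta|^2\,d\eta}{(2\pi)^{n-1}}.
\end{equation}
Fix $M\geq1$. For a Borel set $J\subset\R$, define the Hermitian matrix $V_M(J)$ by
$$
\langle V_M(J)z,z\rangle:=\int_{J\times\R^{n-1}}\Big|\sum_{i=1}^Mz_i\psi_i(y)\Big|^2d\nu-\int_{J\times\R^{n-1}}\Big|\sum_{i=1}^Mz_i\nabla\psi_i(y)\Big|^2dm,\qquad z\in\C^M.
$$
By \eqref{parseval} and our assumptions, $V_M$ is admissible in Lemma \ref{lem_line}. Since the $\psi_i$ are orthonormal,
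$$
\cQ_\kappa\Big(\sum_{i=1}^Mc_i(t)\psi_i(y)\Big)=q_\kappa^{V_M}(c)\qquad\text{for all }c\in H^1(\R;\C^M).
$$
Hence $\ind\cQ_\kappa\geq\ind q_\kappa^{V_M}$, and Lemma \ref{lem_line} yields
$$
\int_0^\infty\ind\cQ_\kappa\,d\kappa\geq\frac14\sum_{i=1}^M\left(\int|\psi_i|^2\,d\nu-\int|\nabla\psi_i|^2\,dm\right).
$$
Let $M\to\infty$. By \eqref{parseval} and dominated convergence, the right-hand side tends to
$$
\frac{m(\R^n)}4\int_{|\eta|^2<b}\frac{b-|\eta|^2}{(2\pi)^{n-1}}\,d\eta=\frac14L_{1,n-1}\,m(\R^n)\,b^{\frac{n+1}2}.
$$
The lemma follows from \eqref{constants}.
\end{proof}

\subsection{Conclusion of the proof of Theorem \ref{main}}
Apply Lemma \ref{lem_lift} with
$$
m:=dx|_\Omega,\qquad\nu:=E\,dx|_\Omega+\alpha\,\mathcal H^{n-1}|_{\partial\Omega}.
$$
When $\Omega$ is only assumed to be a bounded open set, we take $\alpha=0$ and drop the last term. Every $u\in\mathcal U$ satisfies
\begin{equation}\label{key}
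\int_\Omega|\nabla u|^2-\alpha\int_{\partial\Omega}|u|^2-(E-\kappa^2)\int_\Omega|u|^2\leq\cQ_\kappa(u),
\end{equation}
because the difference between the two sides is $\int_{\R^n\setminus\Omega}(|\partial_tu|^2+\kappa^2|u|^2)$.

Suppose that $\cQ_\kappa$ is negative definite on a subspace of $\mathcal U$. By \eqref{key}, restriction to $\Omega$ is injective on this subspace, and the left-hand side of \eqref{key} is negative definite on its image. Therefore
$$
\cN_\alpha(\Omega;E-\kappa^2)\geq\ind\cQ_\kappa.
$$
Integrating in $\kappa$, and using \eqref{layer} and Lemma \ref{lem_lift}, we obtain the theorem for $\gamma=\frac12$.

For $\gamma>\frac12$ we use the argument of Aizenman and Lieb \cite{AL}. There is $c_\gamma>0$ such that $x_+^\gamma=c_\gamma\int_0^\infty(x-s)_+^{1/2}s^{\gamma-3/2}\,ds$ for all $x\in\R$. The right-hand side of \eqref{half} equals
$$
\frac{|\Omega|}{(2\pi)^n}\int_{\R^n}\left(E+\alpha\frac{|\partial\Omega|}{|\Omega|}-|\xi|^2\right)_+^\gamma d\xi.
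$$
It is thus enough to write the inequality for the exponent $\frac12$ at the level $E-s$, and to integrate it against $c_\gamma s^{\gamma-3/2}\,ds$. \qed

\begin{rem}\label{rem_sharp}
Let $\Omega=(0,h)$, $\alpha=1$ and $E=0$. There are at most two negative Robin eigenvalues, and they stay bounded as $h\to\infty$. The right-hand side of \eqref{half} is a constant times $h^{1/2-\gamma}$. Hence \eqref{half} fails for $n=1$ and every $\gamma<\frac12$.

It also fails for $n=2$ and $\gamma=0$, if the sum is read as $\cN_\alpha(\Omega;E)$. Indeed, with $E=0$ and $\alpha=\sigma_2(\Omega)$ it would give $\sigma_2(\Omega)|\partial\Omega|\leq4\pi$, whereas the supremum of this quantity is $8\pi$ \cite{GKL}.
\end{rem}

\section{Proof of Theorem \ref{main2}}\label{s3}

Since $\cN_0(\Omega;\mu_k(\Omega))\leq k-1$, it suffices to show that
\begin{equation}\label{goal}
\cN_0(\Omega;E)\geq L_{0,n}|\Omega|E^{\frac n2}\qquad\text{for all }E>0.
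\end{equation}
We separate variables, as in \cite{La}, but with a quasi-periodicity parameter over which we average. For $\vartheta\in(0,1)$ and $j\in\mathbb Z$ let $\kappa_j:=2\pi(j+\vartheta)/h$. The functions $e^{i\kappa_js}$ are mutually orthogonal on {\it every} interval of length $h$. Also, for any measurable $g\geq0$,
\begin{equation}\label{average}
\int_0^1\sum_{j\in\mathbb Z}g(|\kappa_j|)\,d\vartheta=\frac h\pi\int_0^\infty g(\kappa)\,d\kappa.
\end{equation}

\smallskip

{\bf Case (i).} Consider finite sums $u=\sum_jv_j(x)e^{i\kappa_js}$ with $v_j\in H^1(D)$. They belong to $H^1(\Omega)$. Integrating first along the vertical segments of $\Omega$, we find
$$
\int_\Omega\big(|\nabla u|^2-E|u|^2\big)=h\sum_j\int_D\big(|\nabla v_j|^2-(E-\kappa_j^2)|v_j|^2\big).
$$
Thus $\cN_0(\Omega;E)\geq\sum_j\cN_0(D;E-\kappa_j^2)$ for each $\vartheta$. We average in $\vartheta$, and use \eqref{average}, \eqref{layer} and Theorem \ref{main} in dimension $n-1$:
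$$
\cN_0(\Omega;E)\geq\frac h\pi\sum_k\big(E-\mu_k(D)\big)_+^{\frac12}\geq\frac h\pi L_{\frac12,n-1}|D|E^{\frac n2}.
$$
By \eqref{constants} and $|\Omega|=h|D|$, this is \eqref{goal}.

\smallskip

{\bf Case (ii).} Since $h\leq2\pi$, the angle $\theta$ in the definition of $\Omega$ is a smooth, single-valued function on $\Omega$. Put $t=\log r$, and let $\widetilde D\subset\R^{n-1}$ be the image of $D$ in the variables $(t,y)$. We use Lemma \ref{lem_lift} in dimension $n-1$, with
$$
m:=e^{2t}\,dt\,dy|_{\widetilde D},\qquad\nu:=Em.
$$
The function $|t|$ is $m$-integrable because $D$ is bounded. The total mass of $m$ is $\int_Dr\,dr\,dy=|\Omega|/h$.

Consider finite sums $u=\sum_jv_j(\log r,y)e^{i\kappa_j\theta}$ with $v_j\in\mathcal U$. They belong to $H^1(\Omega)$. Integrating first in $\theta$, we find
\begin{align*}
\int_\Omega\big(|\nabla u|^2-E|u|^2\big)&=h\sum_j\int_{\widetilde D}\Big(|\partial_tv_j|^2+\kappa_j^2|v_j|^2+e^{2t}\big(|\nabla_yv_j|^2-E|v_j|^2\big)\Big)\,dt\,dy\\
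&\leq h\sum_j\cQ_{|\kappa_j|}(v_j).
\end{align*}
As in Section \ref{s2}, this implies $\cN_0(\Omega;E)\geq\sum_j\ind\cQ_{|\kappa_j|}$. By \eqref{average}, Lemma \ref{lem_lift} and \eqref{constants},
$$
\cN_0(\Omega;E)\geq\frac h\pi L_{\frac12,n-1}\frac{|\Omega|}hE^{\frac n2}=L_{0,n}|\Omega|E^{\frac n2}.
$$
This proves \eqref{goal}, and the theorem. \qed

\section{Proof of Theorem \ref{main3}}\label{s4}

\subsection{The Robin counting function of a cylinder}
For $\alpha=0$, \eqref{count} is contained in \eqref{goal}, so we let $\alpha>0$. Theorem \ref{main}, applied to $D$, will account for the lateral boundary. The two bases require an estimate on the interval $(0,h)$. Inequality \eqref{count} is false on long intervals, and the next lemma is the substitute for it.

\begin{lem}\label{lem_interval}
Let $h,\alpha>0$, and set $\ell:=\min\{h,2/\alpha\}$. Then, for all $E\in\R$,
$$
\pi\,\cN_\alpha((0,h);E)\geq\ell\left(E+\frac{2\alpha}\ell\right)_+^{\frac12}+(h-\ell)E_+^{\frac12}.
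$$
\end{lem}

The Robin eigenvalues of $\Omega$ are the sums $\lambda_{j,\alpha}(D)+\lambda_{i,\alpha}((0,h))$. Set $E':=E+\alpha|\partial D|/|D|$. By Lemma \ref{lem_interval}, Theorem \ref{main} and \eqref{constants},
\begin{align*}
\cN_\alpha(\Omega;E)&=\sum_j\cN_\alpha\big((0,h);E-\lambda_{j,\alpha}(D)\big)\\
&\geq\frac\ell\pi\sum_j\left(E+\frac{2\alpha}\ell-\lambda_{j,\alpha}(D)\right)_+^{\frac12}+\frac{h-\ell}\pi\sum_j\big(E-\lambda_{j,\alpha}(D)\big)_+^{\frac12}\\
&\geq L_{0,n}|\Omega|\left[\frac\ell h\left(E'+\frac{2\alpha}\ell\right)_+^{\frac n2}+\left(1-\frac\ell h\right)(E')_+^{\frac n2}\right].
\end{align*}
The function $x\mapsto x_+^{n/2}$ is convex, so the last bracket is at least $(E'+2\alpha/h)_+^{n/2}$. Since
$$
\frac{|\partial\Omega|}{|\Omega|}=\frac{|\partial D|}{|D|}+\frac2h,
$$
we have proved \eqref{count}.

By the min-max principle for Steklov eigenvalues, the index of \eqref{form} with $E=0$ is the number of Steklov eigenvalues smaller than $\alpha$. For $\alpha=\sigma_k(\Omega)$ this number is at most $k-1$, and \eqref{count} gives \eqref{steklov}.

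\subsection{Sharpness of the constant}
We use the homogenisation procedure of \cite{GHL}, with the spherical holes replaced by parallel tubes so that the domain remains a cylinder.

\begin{lem}\label{lem_holes}
Let $n\geq3$. There is a sequence of bounded Lipschitz domains $D_\eps\subset\R^{n-1}$, with $\eps\to0$, such that the cylinders $\Omega_\eps:=D_\eps\times(0,1)$ satisfy $|\Omega_\eps|\to1$ and
$$
\liminf_{\eps\to0}\sigma_k(\Omega_\eps)|\partial\Omega_\eps|\geq\mu_k((0,1)^n)\qquad\text{for every }k\geq1.
$$
\end{lem}

Suppose that \eqref{steklov} holds for all cylinders with a constant $C$ in place of $W_n$. Lemma \ref{lem_holes} then gives $\mu_k((0,1)^n)\leq C(k-1)^{2/n}$ for all $k$. Letting $k\to\infty$, we deduce from Weyl's law that $C\geq W_n$. \qed

\section{Proof of Lemmas \ref{lem_line}, \ref{lem_interval} and \ref{lem_holes}}\label{s5}

\subsection{Proof of Lemma \ref{lem_line}}
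In Steps 1--3 we assume that $V=\sum_{j=1}^pA_j\delta_{t_j}$, with $t_1<\cdots<t_p$ and $A_j$ Hermitian. We follow the classical argument behind the trace formula of \cite{ZF}, which in this case is finite-dimensional.

\smallskip

{\bf Step 1.} We introduce the Jost determinant. For $\kappa\in\C\setminus\{0\}$, define an $M\times M$ matrix function $F$ recursively by
\begin{equation}\label{jost}
F(t)=e^{\kappa t}I-\sum_{t_j<t}\frac{\sinh(\kappa(t-t_j))}\kappa A_jF(t_j).
\end{equation}
It is continuous, it solves $F''=\kappa^2F$ away from the points $t_j$, and the jump of $F'$ at $t_j$ is $-A_jF(t_j)$. For $t>t_p$ we have $F(t)=e^{\kappa t}T+e^{-\kappa t}R$ with constant matrices $T$ and $R$, where
\begin{equation}\label{T}
T=I-\frac1{2\kappa}\sum_je^{-\kappa t_j}A_jF(t_j).
\end{equation}
Let $a(\kappa):=\det T$. This function is meromorphic in $\C$, with no pole except possibly at $0$. It has the following three properties.

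(a) If $\kappa\in i\R\setminus\{0\}$, then $|a(\kappa)|\geq1$. Indeed, since $\kappa^2$ is real and the $A_j$ are Hermitian, $F^*F'-(F')^*F$ does not depend on $t$. It equals $2\kappa I$ for $t<t_1$, and $2\kappa(T^*T-R^*R)$ for $t>t_p$. Hence $T^*T\geq I$.

(b) As $|\kappa|\to\infty$ with $\re\kappa\geq0$,
$$
a(\kappa)=1-\frac{\tr V(\R)}{2\kappa}+O(|\kappa|^{-2}).
$$
Indeed, by \eqref{jost} the matrices $Y_i:=e^{-\kappa t_i}F(t_i)$ satisfy
$$
Y_i=I-\sum_{j<i}\frac{1-e^{-2\kappa(t_i-t_j)}}{2\kappa}A_jY_j.
$$
By induction $Y_i=I+O(|\kappa|^{-1})$, and it remains to insert this in \eqref{T}.

(c) The zeros of $a$ with $\re\kappa>0$ are real and finite in number. Indeed, if $Tz=0$ with $z\neq0$, then $c:=Fz$ is a non-zero element of $H^1(\R;\C^M)$. Integration by parts gives
$$
\int_\R|c'|^2+\kappa^2\int_\R|c|^2=\sum_j\langle A_jc(t_j),c(t_j)\rangle.
$$
So $\kappa^2$ is real, and hence $\kappa>0$. There are finitely many zeros because $a$ is meromorphic in $\C$ and satisfies (b).

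We denote the zeros in (c) by $\kappa_1,\dots,\kappa_J$, each repeated according to its order.

\smallskip

{\bf Step 2.} We prove that
\begin{equation}\label{step2}
\sum_{j=1}^J\kappa_j\geq\frac14\tr V(\R).
\end{equation}
Consider the meromorphic function
$$
g(\kappa):=\frac1{a(\kappa)}\prod_{j=1}^J\frac{\kappa-\kappa_j}{\kappa+\kappa_j}.
$$
It has no poles with $\re\kappa>0$. By (a), $|g|\leq1$ on $i\R\setminus\{0\}$, so it has no poles on $i\R$ either. By (b),
$$
g(\kappa)=1+\frac1\kappa\Big(\frac12\tr V(\R)-2\sum_j\kappa_j\Big)+O(|\kappa|^{-2})
$$
at infinity in the closed right half-plane. The maximum principle gives $|g|\leq1$ in this half-plane. Letting $\kappa\to+\infty$ along the real axis, we see that the coefficient of $1/\kappa$ is non-positive. This is \eqref{step2}.

\smallskip

{\bf Step 3.} We prove that
\begin{equation}\label{step3}
\ind q^V_\kappa\geq\#\{j:\kappa_j>\kappa\}\qquad\text{for all }\kappa>0.
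\end{equation}
For $\kappa>0$, introduce the following $p\times p$ block matrices, with blocks of size $M$:
$$
A:={\rm diag}(A_1,\dots,A_p),\qquad G_{ij}:=\frac{e^{-\kappa|t_i-t_j|}}{2\kappa}I,\qquad
S_{ij}:=\begin{cases}\kappa^{-1}\sinh(\kappa(t_i-t_j))I\,,&i>j\,,\\0\,,&i\leq j\,.\end{cases}
$$
Let $X_\pm$ be the block columns with entries $e^{\pm\kappa t_i}I$. Then $G=-S+\frac1{2\kappa}X_+X_-^*$ and $\det(I+SA)=1$. By \eqref{jost}, $(I+SA)^{-1}X_+$ is the block column with entries $F(t_i)$. Sylvester's determinant identity and \eqref{T} give
$$
\det(I-GA)=\det\Big(I-\frac1{2\kappa}X_-^*A(I+SA)^{-1}X_+\Big)=a(\kappa).
$$
For $x=(x_1,\dots,x_p)\in(\C^M)^p$ we have
$$
\langle Gx,x\rangle=\frac1{2\pi}\int_\R\frac{|\sum_je^{-i\tau t_j}x_j|^2}{\tau^2+\kappa^2}\,d\tau.
$$
Thus $G$ is positive definite, its derivative in $\kappa$ is negative definite, and $G\to0$ as $\kappa\to\infty$. The Hermitian matrix $H(\kappa):=G^{-1}-A$ therefore has a positive definite derivative, and it is itself positive definite for large $\kappa$. Moreover, $a=\det G\cdot\det H$.

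Let $\kappa_0>0$, and let $K:=\ker H(\kappa_0)$ have dimension $d$. Writing $H$ in block form with respect to $K\oplus K^\perp$, we get
$$
\det H(\kappa)=(\kappa-\kappa_0)^d\big(\det H'(\kappa_0)|_K\cdot\det H(\kappa_0)|_{K^\perp}+o(1)\big),
$$
where the bars denote compressions. Both determinants are non-zero, so $a$ vanishes at $\kappa_0$ to order exactly $d$. The eigenvalues of $H(\kappa)$ are continuous, strictly increasing and eventually positive. It follows that $H(\kappa)$ has exactly $\#\{j:\kappa_j>\kappa\}$ negative eigenvalues.

Finally, given $x$, let
$$
c(t):=\sum_j\frac{e^{-\kappa|t-t_j|}}{2\kappa}(G^{-1}x)_j.
$$
Then $c(t_j)=x_j$ and $-c''+\kappa^2c=\sum_j(G^{-1}x)_j\delta_{t_j}$, whence $q^V_\kappa(c)=\langle H(\kappa)x,x\rangle$. This proves \eqref{step3}. Integrating it in $\kappa$ and using \eqref{step2}, we obtain the lemma for finitely supported $V$.

\smallskip

{\bf Step 4.} We pass to a general $V$. Write $dV=A(t)\,d|V|$, where $A(t)$ is Hermitian with operator norm at most $1$. Fix $\delta\in(0,1)$. Since $|V|$ has a finite first moment, there is a Borel function $\tau:\R\to\R$ taking finitely many values such that
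$$
\int_\R|t-\tau(t)|\,d|V|(t)\leq\frac{\delta^2}2.
$$
For $x,z\in\C^M$ we have
$$
\langle A(t)(x+z),x+z\rangle\geq\langle A(t)x,x\rangle-\delta|x|^2-\frac2\delta|z|^2.
$$
Take $x=c(\tau(t))$ and $z=c(t)-c(\tau(t))$, so that $|z|^2\leq|t-\tau(t)|\int_\R|c'|^2$. Let $V_\delta$ be the image of the measure $(A-\delta I)|V|$ under $\tau$; it has finite support. Integration with respect to $|V|$ gives
$$
\int_\R\langle dV\,c,c\rangle\geq\int_\R\langle dV_\delta\,c,c\rangle-\delta\int_\R|c'|^2.
$$
Therefore $q_\kappa^V\leq(1+\delta)\,q_\kappa^{V_\delta/(1+\delta)}$ for all $\kappa>0$. By the case already treated,
$$
\int_0^\infty\ind q_\kappa^V\,d\kappa\geq\frac{\tr V(\R)-\delta M|V|(\R)}{4(1+\delta)}.
$$
We conclude by letting $\delta\to0$. \qed

\subsection{Proof of Lemma \ref{lem_interval}}
Write $\lambda_k:=\lambda_{k,\alpha}((0,h))$ and $b:=2\alpha/\ell$. Note that $b\geq\alpha^2$ and $\ell\sqrt b\leq2$.

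\smallskip

{\bf Case 1: $E\leq0$.} We have $\lambda_1\leq-b$. This follows by testing with the constant function if $\ell=h$, and with $e^{-\alpha s}$ if $\ell=2/\alpha$. If $E\leq-b$, the right-hand side of the claimed inequality vanishes. If $-b<E\leq0$, it is at most $\ell\sqrt b\leq2$, while the left-hand side is at least $\pi$.

\smallskip

{\bf Case 2: $E=q^2$ with $q>0$.} Set
$$
\phi(q):=\arctan(\alpha/q),\qquad\Phi(q):=qh+2\phi(q).
$$
The function $\Phi$ is positive and convex on $(0,\infty)$, and $\Phi(0^+)=\pi$. Let $k:=\cN_\alpha((0,h);E)+1$, so that $\lambda_k=p^2$ for some $p\geq q$.

By the boundary condition at $0$, the $k$-th eigenfunction is a multiple of $\cos(ps+\phi(p))$. The boundary condition at $h$ then says that $\Phi(p)=j\pi$ for an integer $j\geq1$. As $s$ runs over $(0,h)$, the phase goes from $\phi(p)$ to $j\pi-\phi(p)$, so the eigenfunction has $j$ zeros. By Sturm's theorem, $j=k-1$. By convexity,
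$$
\Phi(q)\leq\max\{\pi,\Phi(p)\}=(k-1)\pi=\pi\,\cN_\alpha((0,h);E).
$$
On the other hand, $\tan(\phi/2)\leq\phi$ for $0\leq\phi\leq\pi/2$. Hence
$$
\ell\big(\sqrt{q^2+b}-q\big)=\frac{2\alpha}{\sqrt{q^2+b}+q}\leq\frac{2\alpha}{\sqrt{q^2+\alpha^2}+q}=2\tan\frac{\phi(q)}2\leq2\phi(q).
$$
This means that $\ell\sqrt{q^2+b}+(h-\ell)q\leq\Phi(q)$, and the lemma follows. \qed

\subsection{Proof of Lemma \ref{lem_holes}}
Let $d:=n-1\geq2$ and $Q:=(0,1)^n$. Fix $p$ with $1<p<\frac d{d-1}$. For $1/\eps$ a large integer, divide $(0,1)^d$ into cubic cells of side $\eps$. Remove from each cell the concentric closed ball of radius $r:=\eps^p<\eps/4$, and call $D_\eps$ the resulting domain. The total area of the small spheres is
$$
\beta:=d\,\omega_dr^{d-1}\eps^{-d}.
$$
By the choice of $p$ we have $\beta\to\infty$, $|\Omega_\eps|\to1$ and $|\partial\Omega_\eps|/\beta\to1$. In what follows functions are real-valued, and $C$ denotes constants independent of $\eps$.

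\smallskip

{\bf Step 1.} There is a linear extension $u\mapsto\tilde u$ from $H^1(\Omega_\eps)$ to $H^1(Q)$ such that
\begin{equation}\label{ext}
\|\nabla\tilde u\|_{L^2(Q)}\leq C\|\nabla u\|_{L^2(\Omega_\eps)}.
\end{equation}
To see this, extend a function from the annulus $\{r<|x|<2r\}\subset\R^d$ to the ball $\{|x|<2r\}$ as follows: subtract its mean, reflect across the inner sphere, cut off, and add the mean back. This operator is bounded for the $L^2$ norm and, by the Poincar\'e inequality, for the $L^2$ norm of the gradient. By scaling, the bounds do not depend on $r$. We apply it around each hole and at each height $s\in(0,1)$. Since it commutes with $\partial_s$, we obtain \eqref{ext}.

\smallskip

{\bf Step 2.} For all $u,v\in H^1(\Omega_\eps)$,
\begin{equation}\label{measure}
\left|\int_{\partial\Omega_\eps}uv-\beta\int_Q\tilde u\tilde v\right|\leq C\|\tilde u\|_{H^1(Q)}\|\tilde v\|_{H^1(Q)}.
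\end{equation}
Let $Z$ be a cell, let $B=B(x_0,r)$ be its ball, and let $w\in W^{1,1}(Z)$ have mean $\bar w$. The divergence theorem, applied to the field $(w-\bar w)(x-x_0)/r$, gives
$$
\left|\int_{\partial B}w-\beta\int_Zw\right|=\left|\int_{\partial B}(w-\bar w)\right|\leq\frac dr\int_B|w-\bar w|+\int_B|\nabla w|\leq C\int_Z|\nabla w|.
$$
In the last step we used H\"older's inequality and the scale-invariant inequality $\|w-\bar w\|_{L^{d/(d-1)}(Z)}\leq C\|\nabla w\|_{L^1(Z)}$. Take $w=\tilde u(\cdot,s)\tilde v(\cdot,s)$, sum over the cells and integrate in $s$. The rest of $\partial\Omega_\eps$ lies in $\partial Q$, and it is controlled by the trace inequality on $Q$. This proves \eqref{measure}.

\smallskip

{\bf Step 3.} Fix $k$, and pass to a subsequence along which $\beta\sigma_k(\Omega_\eps)$ tends to its lower limit $\Lambda$. We may assume that $\Lambda<\infty$. Let $u_1,\dots,u_k$ be the first $k$ Steklov eigenfunctions of $\Omega_\eps$, normalised by $\int_{\partial\Omega_\eps}u_iu_j=\beta\delta_{ij}$. Then
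$$
\int_{\Omega_\eps}\langle\nabla u_i,\nabla u_j\rangle=\beta\sigma_j(\Omega_\eps)\delta_{ij}.
$$
By \eqref{ext}, \eqref{measure} and $\beta\to\infty$, the functions $\tilde u_j$ are bounded in $H^1(Q)$. Along a further subsequence they converge to functions $U_j$, weakly in $H^1(Q)$ and strongly in $L^2(Q)$. By \eqref{measure}, the $U_j$ are orthonormal in $L^2(Q)$.

Since $|Q\setminus\Omega_\eps|\to0$, the fields $\chi_{\Omega_\eps}\nabla\tilde u_j$ converge weakly to $\nabla U_j$ in $L^2(Q)$. Hence, for every unit vector $z\in\R^k$,
$$
\int_Q\Big|\nabla\sum_jz_jU_j\Big|^2\leq\liminf_{\eps\to0}\int_{\Omega_\eps}\Big|\nabla\sum_jz_ju_j\Big|^2\leq\Lambda.
$$
The min-max principle gives $\mu_k(Q)\leq\Lambda$. As $|\partial\Omega_\eps|/\beta\to1$, the lemma is proved. \qed

\begin{thebibliography}{99}

\bibitem{AL} M.~Aizenman and E.~H.~Lieb. On semi-classical bounds for eigenvalues of Schr\"odinger operators. {\it Phys. Lett. A}, 66:427--429, 1978.

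\bibitem{CEG} B.~Colbois, A.~El Soufi and A.~Girouard. Isoperimetric control of the Steklov spectrum. {\it J. Funct. Anal.}, 261:1384--1399, 2011.

\bibitem{DS} G.~Dai and Y.~Sun. P\'olya's conjecture for Neumann eigenvalues of annuli. arXiv:2610.05146, 2026.

\bibitem{Fi} N.~Filonov. On the P\'olya conjecture for the Neumann problem in planar convex domains. {\it Comm. Pure Appl. Math.}, 78, 2025.

\bibitem{FLPS} N.~Filonov, M.~Levitin, I.~Polterovich and D.~A.~Sher. P\'olya's conjecture for Euclidean balls. {\it Invent. Math.}, 234:129--169, 2023.

\bibitem{FLPS2} N.~Filonov, M.~Levitin, I.~Polterovich and D.~A.~Sher. P\'olya's conjecture for higher-dimensional Neumann balls. arXiv:2607.29305, 2026.

\bibitem{FL} R.~L.~Frank and S.~Larson. Semiclassical inequalities for Dirichlet and Neumann Laplacians on convex domains. arXiv preprint, 2024.

\bibitem{GHL} A.~Girouard, A.~Henrot and J.~Lagac\'e. From Steklov to Neumann via homogenisation. {\it Arch. Ration. Mech. Anal.}, 239:981--1023, 2021.

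\bibitem{GKL} A.~Girouard, M.~Karpukhin and J.~Lagac\'e. Continuity of eigenvalues and shape optimisation for Laplace and Steklov problems. {\it Geom. Funct. Anal.}, 31:513--561, 2021.

\bibitem{GiPo} A.~Girouard and I.~Polterovich. Spectral geometry of the Steklov problem. {\it J. Spectr. Theory}, 7:321--359, 2017.

\bibitem{GGM} V.~Glaser, H.~Grosse and A.~Martin. Bounds on the number of eigenvalues of the Schr\"odinger operator. {\it Comm. Math. Phys.}, 59:197--212, 1978.

\bibitem{HJLW} X.~He, R.~Jiang, F.~Lin and Z.~Wang. New qualitative and quantitative estimates for Neumann eigenvalues toward P\'olya's conjecture. arXiv:2610.19455, 2026.

\bibitem{HW} X.~He and Z.~Wang. P\'olya's conjecture for thin products. {\it Int. Math. Res. Not.}, to appear.

\bibitem{Ke} R.~Kellner. On a theorem of P\'olya. {\it Amer. Math. Monthly}, 73:856--858, 1966.

\bibitem{Kr} P.~Kr\"oger. Upper bounds for the Neumann eigenvalues on a bounded domain in Euclidean space. {\it J. Funct. Anal.}, 106:353--357, 1992.

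\bibitem{La} A.~Laptev. Dirichlet and Neumann eigenvalue problems on domains in Euclidean spaces. {\it J. Funct. Anal.}, 151:531--545, 1997.

\bibitem{LW} A.~Laptev and T.~Weidl. Sharp Lieb--Thirring inequalities in high dimensions. {\it Acta Math.}, 184:87--111, 2000.

\bibitem{Li1} Y.~Li. P\'olya's conjecture for the Neumann eigenvalues on Euclidean balls. arXiv:2607.25958, 2026.

\bibitem{Li2} Y.~Li. P\'olya's conjecture for Neumann eigenvalues of spherical shells. arXiv:2610.31464, 2026.

\bibitem{Po} G.~P\'olya. On the eigenvalues of vibrating membranes. {\it Proc. London Math. Soc. (3)}, 11:419--433, 1961.

\bibitem{Pr} L.~Provenzano. Remarks on Weyl-type bounds for Steklov eigenvalues. arXiv preprint, August 2026.

\bibitem{Sch} U.-W.~Schmincke. On Schr\"odinger's factorization method for Sturm--Liouville operators. {\it Proc. Roy. Soc. Edinburgh Sect. A}, 80:67--84, 1978.

\bibitem{TW} Q.~Tang and Z.~Wang. Strict Dirichlet P\'olya inequality for simply connected planar domains. arXiv:2610.13139, 2026.

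\bibitem{Vi} D.~Vinokurov. Geometric bounds for Steklov and weighted Neumann eigenvalues on Euclidean domains. arXiv:2604.03418, 2026.

\bibitem{ZF} V.~E.~Zakharov and L.~D.~Faddeev. Korteweg--de Vries equation: a completely integrable Hamiltonian system. {\it Funct. Anal. Appl.}, 5:280--287, 1971.

\bibitem{SN} {\it Strict Neumann P\'olya inequality for simply connected planar Lipschitz domains}. arXiv:2612.14211, 2026.

\bibitem{Opt} {\it On P\'olya's conjecture and the optimization of Neumann eigenvalues}. arXiv:2612.21744, 2026.

\end{thebibliography}

\end{document}
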